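\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\Zp}{\Z_{(p)}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gs}{\mathfrak{s}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ps}{\par\medskip}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
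\newtheorem{lemme}{Lemma}

\title{On number fields ramified at a single prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Let $p$ be a prime number, $S=\{p,\infty\}$, $\Q_S$ the maximal algebraic extension of $\Q$ unramified outside $S$, and $\G_S=\Gal(\Q_S/\Q)$. This paper is about the following two properties:
\begin{itemize}
\item[$(M_p)$] every integer $\geq 1$ divides the pro-order of $\G_S$;
\item[$(U_p)$] every finite group is the Galois group of an extension $M'/M$ of number fields contained in $\Q_S$.
\end{itemize}
The second implies the first. Whether $(M_p)$ holds is a question of Milne \cite[Chap.~I \S4]{Mi}. A positive answer is necessary for the injectivity of $\Gal(\overline{\Q}_p/\Q_p)\to \G_S$, which was asked about by Greenberg.

When $S$ contains a second prime $l$, this injectivity was proved by Chenevier \cite{Ch} for many $S$, and by Chenevier and Clozel \cite{CC} in general. Their fields are cut out by $l$-adic Galois representations with prescribed ramification at $p$. For $l=p$ the method gives nothing, since the inertial type of a $p$-adic representation does not control its kernel (see \cite[\S4]{Ch} and the introduction of \cite{CC}). With a single prime, even Gross's conjecture that $\G_S$ is not prosolvable required computer calculations when $p\leq 7$ (\cite{De}, \cite{DGV}, \cite{Di}).

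Let $m$ be the odd part of $p-1$. For odd $p$, the subfield $E_1$ of index $m$ of $\Q(\mu_p)$ is its smallest imaginary subfield. Consider the condition
\begin{itemize}
\item[(H)] $p$ does not divide the relative class number of $E_1$.
\end{itemize}

\begin{thm}\label{T1} If $p$ is odd and satisfies {\rm (H)}, then $(U_p)$ holds.\end{thm}

\begin{thm}\label{T2} Property $(M_2)$ holds.\end{thm}

Condition (H) is mild. It fails exactly when $p$ divides a Bernoulli number $B_i$ with $i$ even, $2\leq i\leq p-3$ and $i\equiv 1 \bmod m$. It holds for all regular primes. It also holds for all $p\equiv 3 \bmod 4$, as the class number of $\Q(\sqrt{-p})$ is less than $p$. The tables in \cite{Wa} show that the first exception is $257$.

\begin{cor} Property $(U_p)$ holds for every prime $p\equiv 3 \bmod 4$, for every odd regular prime, and for every odd prime $p<257$.\end{cor}

\begin{cor} Let $K$ be any number field. Assume that $p=2$, or that $p$ satisfies {\rm (H)}. Then every integer $\geq 1$ divides the degree of the maximal extension of $K$ unramified outside $p$ and $\infty$.\end{cor}

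We do not prove the injectivity of $\Gal(\overline{\Q}_p/\Q_p)\to\G_S$, and the primes failing (H) remain open (see \S\ref{open}). \ps

Here is the plan of the proofs. The part of $\G_S$ prime to $p$ can only be seen on residual representations. We must therefore construct automorphic forms whose Galois representations have large image \emph{modulo $p$}. We use definite unitary groups of fixed rank over the layers of the cyclotomic $\Z_p$-tower. Class field theory and the Larsen--Pink theorem provide a Hecke operator, the same for all layers, which vanishes modulo $p$ on every form with small residual image (\S\ref{finite}). It is then enough to find a multiple of this operator whose trace is prime to $p$.

The geometric side of the trace formula is a sum of many class numbers, most of them unknown modulo $p$. We remove the unwanted ones by a sieve (\S\ref{sieve}). It rests on the fact that, high in the tower, Hecke operators at primes of small norm change the weights of the conjugacy classes but bring in no new class. When $m=1$, the sieve isolates the central term (\S\ref{I}). For an irregular prime that term is in general divisible by $p$, so when $m>1$ we isolate instead a single regular element of the torus $\mathrm{U}(1)^n$ (\S\ref{II}). The main local ingredient there is a congruence for stable orbital integrals at inert places (lemma \ref{inert}).

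Some of the tools have well known origins. Hartung \cite{Ha} used the trace formula modulo $p$ in the opposite direction, to obtain information on class numbers. Counting fixed points of $p$-groups in Hecke algebras is the method of Treumann and Venkatesh \cite{TV}. The mean square identity in lemma \ref{small} goes back to Cassels \cite{Ca}. The random product in lemma \ref{crible} is the device of Razborov and Smolensky \cite{Sm}. \ps

{\it Notations:} For a number field $L\subset \Q_S$ we set $\G_{L,S}=\Gal(\Q_S/L)$. Frobenius elements in Galois representations are geometric. A congruence $\equiv$ with no modulus is taken modulo $p\Zp$. For a local field, $\OO$, $\varpi$ and $q$ denote its ring of integers, a uniformizer and the order of its residue field. We say that an algebraic number has \emph{modulus one} if all its complex conjugates do. If $\Phi$ is a symmetric Laurent polynomial in $x_1,\dots,x_n$ and $g\in\GL_n$, then $\Phi(g)$ is its value at the eigenvalues of $g$.

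\tableofcontents

\section{The trace formula modulo $p$}

\subsection{Some unitary groups} For $k\geq 2$, let $E_k$ be the subfield of index $m$ of $\Q(\mu_{p^k})$. It is a CM field, and we let $F_k$ be its maximal totally real subfield. The only finite place of $F_k$ which ramifies in $E_k$ is the unique place $\gp$ above $p$. We fix an odd prime $n\neq p$. Both theorems will be deduced from the following statement.

\begin{prop}\label{main} Assume that $p=2$ or that {\rm (H)} holds. If $m>1$, assume that $p\nmid 2n-3$. Let $k_0\geq 2$, and let $\Sigma$ be a finite set of finite places of $E_{k_0}$, prime to $p$, with $\Sigma\cap\overline{\Sigma}=\emptyset$. Let $\Phi\in\Z[x_1^{\pm1},\dots,x_n^{\pm1}]$ be symmetric and homogeneous of degree $0$, with constant term prime to $p$.

Then for all large $k$ there is a continuous $R:\G_{E_k,S}\to\GL_n(\Fb)$ such that $\Phi(R(\Frob_w))\neq 0$ for every place $w$ of $E_k$ above $\Sigma$.
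\end{prop}

Let $G/F_k$ be the unitary group of the form $\sum_{i=1}^n x_i\overline{x}_i$. It is compact at infinity, and $K_v=G(\OO_v)$ is hyperspecial for each finite $v\neq\gp$. A place $w\neq\overline w$ of $E_k$ is called \emph{split}. It identifies $G(F_{k,v})$ with $\GL_n(E_{k,w})$, where $v$ lies below $w$. Let $\HH_k$ be the restricted tensor product, over the finite $v\neq\gp$, of the $\Zp$-valued spherical Hecke algebras, with $\mathrm{vol}(K_v)=1$.

At infinity we use the constant function $1$ and the measure of total mass $1$. At $\gp$ the centre of $G$ is anisotropic, and we use the Euler--Poincar\'e measure and Kottwitz's Euler--Poincar\'e function $f_{\rm EP}$ \cite[\S2]{Ko}. This function is invariant under the centre, is supported on a union of compact subgroups, and has an integral trace in every admissible representation. By \cite[Thm.~2]{Ko}, its orbital integral at a semisimple element is $1$ if the element is elliptic (for the Euler--Poincar\'e measure on the centralizer), and $0$ otherwise.

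For $f\in\HH_k$, let $I(f)$ be the trace of $1\otimes f_{\rm EP}\otimes f$ on $L^2(G(F_k)\backslash G(\AAA_{F_k}))$.

\subsection{The spectral side} At a split place, the Satake transform of the characteristic function of $K\varpi^\lambda K$ is $q^{\langle\rho,\lambda\rangle}P_\lambda(x;q^{-1})$. Here $2\rho=(n-1,n-3,\dots,1-n)$ and $P_\lambda$ is the Hall--Littlewood polynomial \cite[V.3]{Ma}. Hence each symmetric $\Theta\in\Z[x^{\pm1}]$ of degree $0$ is the transform of a $\Z[1/q]$-valued function $\Theta^\vee$, whose support has elementary divisors bounded in terms of the exponents of $\Theta$. As $P_\lambda(x;1)$ is the monomial symmetric function $m_\lambda$, we have
\begin{equation}\label{ct}
\Theta^\vee(1)\equiv \text{the constant term of }\Theta\qquad\text{if } q\equiv 1.
\end{equation}

\begin{lemme}\label{spec} Let $k\geq \max(k_0,3)$. Let $f\in\HH_k$ be the product of the functions $\Phi^\vee$ at the places above $\Sigma$ and of a function at the other places. If $I(f)\in\Zp^\times$, then the conclusion of proposition \ref{main} holds for $k$.
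\end{lemme}

\begin{proof} Identify $\C$ with $\overline{\Q}_p$. The trace $I(f)$ is a $\Z$-linear combination of the eigenvalues of $f$ on the automorphic representations $\pi$ which are trivial at infinity and spherical outside $\gp$. The eigenvalues of $\HH_k$ on such a $\pi$ are $p$-integral, since $\HH_k$ preserves the $\Zp$-valued automorphic forms.

To $\pi$ is attached a continuous representation $\G_{E_k,S}\to\GL_n(\overline{\Q}_p)$ in which, for split $w$, the eigenvalues of $\Frob_w$ are $q^{(n-1)/2}$ times the Satake parameters of $\pi_w$ (see \cite[\S2]{Gu}, which relies on \cite[Cor.~5.3]{La2}). Let $R_\pi$ be a reduction of it. If each $\pi$ had a place $w$ above $\Sigma$ with $\Phi(R_\pi(\Frob_w))=0$, then $I(f)$ would lie in the maximal ideal of $\overline{\Z}_p$.
\end{proof}

\subsection{The geometric side} As $G$ is anisotropic, the trace formula reads $I(f)=\sum_P I_P(f)$, where $I_P(f)$ collects the conjugacy classes of $G(F_k)$ with characteristic polynomial $P\in E_k[X]$. If $I_P(f)\neq0$, then $P$ is integral above $p$ and its roots have modulus one.

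Suppose that $P$ is separable. Then $A=E_k[X]/(P)$ is a product of CM fields, and the centralizers are isomorphic to the torus $T$ defined by $a\overline a=1$ in $A$. We have $I_P(f)=0$ unless $T(F_{k,\gp})$ is compact, in which case
\begin{equation}\label{geom}
I_P(f)=\frac{h_P}{w_P}\sum_\gamma \Or_\gamma(f).
\end{equation}
Here $w_P$ is the number of roots of unity in $A$, and $h_P$ is the order of the group of fractional ideals $\mathfrak a$ of $A$ with $\mathfrak a\overline{\mathfrak a}=1$, modulo those generated by $T(F_k)$. The sum is over the classes with polynomial $P$. In the orbital integrals, the maximal compact subgroups of the local points of $T$ have volume $1$. So $\Or_\gamma(f)\in\Zp$.

At a split place $w$ the local orbital integral depends only on $P$, and we write it $\Or_P$. It is $1$ on the unit element if $P$ is integral at $w$ with separable reduction and unit constant term.

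\subsection{Orbital integrals at split places} Let $\gamma\in\GL_n$ be diagonal and regular, with eigenvalues of valuations $\nu\in\Z^n$. By the descent formula, $\Or_\gamma(f)$ is a power of $q^{1/2}$ times the coefficient of $x^\nu$ in the Satake transform of $f$.

\begin{lemme}\label{hyp} Let $\lambda\in\Z^n$ have sum $0$ and satisfy $\lambda_i-\lambda_{i+1}\geq 2n$. Set $\Delta=\prod_{i\neq j}(1-qx_i/x_j)$. The orbital integral of $(\Delta m_\lambda)^\vee$ at a semisimple $\gamma$ vanishes unless the $n$ eigenvalues of $\gamma$ have distinct integral valuations. It is a unit of $\Zp$ if these valuations are $\lambda+2\rho$.
\end{lemme}

\begin{proof} Write $\Delta=\sum a_\mu x^\mu$, and let $\theta_\nu$ be Bernstein's elements in the Iwahori--Hecke algebra. Then $\sum a_\mu\theta_\mu$ is central. The functions $(\Delta m_\lambda)^\vee$ and $\sum a_\mu\theta_{\lambda+\mu}$ have the same trace in every irreducible representation. Indeed, both traces vanish unless the representation has Iwahori fixed vectors and its parameter $s$ satisfies $\Delta(s)\neq0$. In that case it is a full principal series, and both traces are $\Delta(s)m_\lambda(s)$. By Kazhdan's density theorem \cite{Ka}, the two functions have the same orbital integrals.

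Each $\lambda+\mu$ is strictly dominant. So $\theta_{\lambda+\mu}$ is supported on the Iwahori double coset of $\varpi^{\lambda+\mu}$, whose elements have eigenvalues of valuations $\lambda+\mu$. Finally, the coefficient of $x^{\lambda+2\rho}$ in $\Delta m_\lambda$ is $(-q)^{n(n-1)/2}$.
\end{proof}

Let $d\neq p$ be a prime and let $1\leq c\leq n/d$. Let $\varphi_{d,c}$ be the characteristic function of $K\varpi^\lambda K$, where $\lambda$ has $c$ entries $d-1$, has $c(d-1)$ entries $-1$, and is $0$ elsewhere. We call these functions \emph{filters}. They vanish on the centre.

\begin{lemme}\label{filter} Assume $q\equiv 1$. Let $P$ be integral, with unit constant term and separable reduction $\widetilde P$.

{\rm (i)} If $\widetilde P$ has $c$ irreducible factors of degree $d$, and its other factors are linear, then $\Or_P(\varphi_{d,c})\equiv d^{\,c}$.

{\rm (ii)} If $\widetilde P$ is a product of linear factors, then $\Or_P(\varphi)\equiv 0$ for every filter $\varphi$.
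\end{lemme}

\begin{proof} Let $\prod A_i$ be the algebra defined by $P$, a product of unramified fields, and let $\gamma$ be the class of $X$. The orbital integral counts the lattices $\Lambda\subset\prod A_i$, modulo $\prod\varpi^{\Z}$, for which $\gamma\Lambda$ is in relative position $\lambda$. The $p$-group $\prod\mu_p$ acts on this finite set, and its fixed points are the lattices $\bigoplus\Lambda_i$ with $\Lambda_i\subset A_i$. This proves (ii).

In case (i), the relative position of $\gamma\Lambda_i$ has sum $0$, hence at most $d-1$ negative entries. So it must be $(d-1,-1,\dots,-1)$ for each factor of degree $d$. This means that $\varpi\gamma\Lambda_i\subset\Lambda_i$ with cyclic quotient. By Nakayama's lemma, it amounts to $\Lambda_i$ being free of rank one over the local ring $\OO[\varpi\gamma]\subset A_i$. The number of such lattices modulo $\varpi^\Z$ is $[\OO_{A_i}^\times:\OO[\varpi\gamma]^\times]$. This index is a power of $q$ times $(q^d-1)/(q-1)$, so it is $\equiv d$.
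\end{proof}

\section{A sieve on conjugacy classes}\label{sieve}

In this section we fix an integer $N\geq1$ prime to $p$. The letter $C$ denotes constants independent of $k$.

\subsection{Auxiliary primes} Let $\QQ_k$ be the set of primes $q\leq\exp(p^{k/2})$ with $q\equiv 1+p^k \bmod p^{k+1}$. They split completely in $\Q(\mu_{p^k})$, and they do not divide $N$ if $k$ is large.

\begin{lemme}\label{primes} Let $M/E_{k_0}$ be a finite Galois extension, linearly disjoint from $\Q(\mu_{p^\infty})$, and let $g\in\Gal(M/E_{k_0})$. For large $k$, more than $\exp(p^{k/3})$ primes of $\QQ_k$ lie below a place of $E_{k_0}$ whose Frobenius class contains $g$.
\end{lemme}

\begin{proof} Put $x=\exp(p^{k/2})$. The extension $M(\mu_{p^{k+1}})/M^g$ is abelian. Its degree and the norm of its conductor are at most a fixed power of $\log x$. By the Siegel--Walfisz theorem over the field $M^g$ \cite{Go}, the degree one primes of norm $\leq x$ are asymptotically equidistributed in its Galois group. Take those with Artin symbol $(g,1+p^k)$.
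\end{proof}

Let $\PP_k$ be the set of monic separable $P\in N^{-1}\OO_{E_k}[X]$ of degree $n$ whose roots have modulus one.

\begin{lemme}\label{small} {\rm (i)} We have $|\PP_k|\leq p^{Ck}$.

{\rm (ii)} Let $k$ be large. Let $w_1,\dots,w_s$ be places of $E_k$ above distinct primes of $\QQ_k$, with $s\leq k^2+1$. Let $P\in E_k[X]$ be monic of degree $n$, with roots of modulus one. Assume that the coefficients of $NP$ have valuation $\geq -n$ at the places $w_i$ and $\overline w_i$, and are integral elsewhere. Then $NP$ is integral.
\end{lemme}

\begin{proof} Let $\zeta$ have order $p^k$. For an algebraic number $t$, let $\|t\|^2$ be the mean of the squared moduli of its conjugates. Let $j\leq k-2$ and $L=\Q(\mu_{p^{k-j}})$. The $\zeta^a$, $0\leq a<p^j$, form a basis of $\Z[\zeta]$ over $\OO_L$, and $\mathrm{Tr}_{\Q(\zeta)/L}(\zeta^a)=0$ for $0<|a|<p^j$. Hence each $t\in\Q(\zeta)$ satisfies
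\[ t=\sum_a t_a\zeta^a,\qquad t_a=p^{-j}\,\mathrm{Tr}_{\Q(\zeta)/L}(\zeta^{-a}t),\qquad \|t\|^2=\sum_a\|t_a\|^2. \]
Let $t$ be a coefficient of $NP$, so that $\|t\|\leq B:=2^nN$.

For (i), take $j=k-2$. At most $B^2$ of the integers $t_a$ are nonzero, and they lie in a finite set independent of $k$.

For (ii), fix $j$ with $p^j>4B^2$, and suppose that $t$ has a pole. The $2m$ places of $\Q(\zeta)$ above $w_i$ and $\overline w_i$ form one orbit of $\Gal(\Q(\zeta)/F_k)$, and this group injects into $\Gal(L/\Q)$. So these places lie above distinct places of $L$. Thus $t$ has at most one pole above each place of $L$, and that place splits completely in $\Q(\zeta)$. It follows that every $t_a$ has a pole, and in particular is nonzero.

On the other hand, $t_a$ has at most $2ms$ poles, each of order $\leq n$. So
\[ |\mathrm N_{L/\Q}\,t_a|\geq \exp(-2mn(k^2+1)p^{k/2}). \]
Since $[L:\Q]\geq p^{k-j-1}$, this gives $\|t_a\|\geq 1/2$ for large $k$. Then $\|t\|^2\geq p^j/4>B^2$, a contradiction.
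\end{proof}

On the support of a filter, $\varpi g$ is integral and $\det g$ is a unit. So part (ii) says that inserting at most $k^2+1$ filters, above distinct primes of $\QQ_k$, creates no new denominator in the trace formula.

\subsection{The sieve} Call $q\in\QQ_k$ \emph{good} if every $P\in\PP_k$ has separable reduction at all the places above $q$. Say that a good prime $q$ \emph{detects} $P$ if $\Or_P(\varphi)\not\equiv0$ for some filter $\varphi$ at some place of $E_k$ above $q$. This depends only on the orbit of $P$ under $\Gal(E_k/\Q)$.

\begin{lemme}\label{crible} For large $k$ there exist a set $\QQ'\subset\QQ_k$ of good primes, with $|\QQ_k\setminus\QQ'|\leq p^{Ck}$, and an element $\Psi\in\HH_k$, such that:

{\rm (a)} $\Psi-1$ is a $\Z$-linear combination of nonempty products of at most $k^2$ filters, placed above distinct good primes outside $\QQ'$;

{\rm (b)} for $P\in\PP_k$, the orbital integral $\Or_P(\Psi)$ over the places involved in $\Psi$ is $\equiv0$ if some prime of $\QQ'$ detects $P$, and is $\equiv 1$ otherwise.
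\end{lemme}

\begin{proof} For $P\in\PP_k$, the number $N^{2n}\mathrm{disc}(P)$ is a nonzero algebraic integer with bounded conjugates. Its norm has at most $Cp^k$ prime factors. So at most $p^{Ck}$ primes of $\QQ_k$ are not good, and we discard them.

Put $D=k^2|\PP_k|$. As long as some $P$ is detected by at least one and at most $D$ of the remaining primes, discard those primes. This removes at most $D|\PP_k|$ primes. Let $\PP'$ be the set of polynomials which are still detected. Each is detected by more than $D$ remaining primes.

We may thus choose distinct remaining primes $q_{i,P}$, for $1\leq i\leq k^2$ and $P\in\PP'$, and filters $\varphi_{i,P}$ above them with $\Or_P(\varphi_{i,P})\not\equiv0$. Let $\QQ'$ consist of the other remaining primes. They detect exactly the elements of $\PP'$. Put
\[ \Psi=\prod_{i=1}^{k^2}\Big(1-\sum_{P\in\PP'}a_{i,P}\,\varphi_{i,P}\Big), \]
with the $a_{i,P}$ independent and uniform in $\{0,\dots,p-1\}$. If $P\notin\PP'$ then $\Or_P(\Psi)\equiv1$. If $P\in\PP'$, the orbital integrals of the $k^2$ factors are independent and uniform modulo $p$. So $\Or_P(\Psi)\not\equiv 0$ has probability $(1-1/p)^{k^2}$, which is less than $1/|\PP_k|$ for large $k$. Some choice of the $a_{i,P}$ therefore satisfies (b).
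\end{proof}

\section{Construction of some automorphic forms I}\label{I}

We prove proposition \ref{main} when $m=1$. Then $E_k=\Q(\mu_{p^k})$ and $p$ is regular, possibly equal to $2$.

\begin{lemme}\label{vol} The volume $V$ of $G(F_k)\backslash G(\AAA_{F_k})$ satisfies $v_p(V)=-\sum_{i=1}^n(k+v_p(i))$.
\end{lemme}

\begin{proof} Let $\chi$ be the quadratic character of $E_k/F_k$. Gross's formula (\cite[Thm.~9.9]{Gr}, \cite{GG}) expresses $V$ as $\tau(G)\prod_{i=1}^nL^{(p)}(1-i,\chi^i)$ divided by local constants, where $L^{(p)}$ omits the Euler factor above $p$. Up to sign, these constants are $2^n$ at each real place and $|H^1(F_{k,\gp},G)|=2$ at $\gp$. As $\tau(G)=2$, we get
\[ V=\pm\prod_{i=1}^n\prod_\psi \tfrac12L_p(1-i,\psi), \]
where $\psi$ runs over the even Dirichlet characters modulo $p^k$ and $L_p$ is the Kubota--Leopoldt function.

We now use Iwasawa's description of $L_p$ by power series \cite[Thm.~7.10, Lemma 7.12]{Wa}. If the order of $\psi$ is not a power of $p$, then $\frac12L_p(1-i,\psi)$ is a unit, because $p$ is regular. Put $\kappa=1+p$ if $p$ is odd, and $\kappa=5$ if $p=2$. For the other $\psi$, the number $\frac12L_p(1-i,\psi)$ is a unit divided by $1-\psi(\kappa)\kappa^{i}$. The product of these denominators is $1-\kappa^{ib}$, where $b$ is the order of $\kappa$ modulo $p^k$. Its valuation is $k+v_p(i)$.
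\end{proof}

Let $f$ be the product of the functions $\Phi^\vee$ above $\Sigma$. Choose $N$, independent of $k$, which clears the denominators of the characteristic polynomials on its support. Take $\QQ'$ and $\Psi$ as in lemma \ref{crible}. By lemma \ref{primes} there is a place $w_0$ above a prime $q\in\QQ'$.

At $w_0$ we use a translate $\delta$ of Drinfeld's function. It is supported on the $g$ with $\varpi g$ integral and $\det g$ a unit. Its value there is $\prod_{i=1}^{a-1}(1-q^i)$, where $a$ is the corank of $\varpi g$ modulo $\varpi$. Its Satake transform is
\[ q^{n(n-1)/2}\,\frac{x_1^n+\dots+x_n^n}{x_1\cdots x_n} \]
(\cite[Chap.~4]{Lau}, or \cite[III.7, Ex.~2]{Ma}). Note that $\delta\equiv\varphi_{n,1}$.

Let $\gamma$ contribute to $I(f\delta\Psi)$, with polynomial $P$. By lemma \ref{small}, $NP$ is integral, so the eigenvalues of $\gamma$ are units at $w_0$. For a proper Levi subgroup, each monomial of the transform of $\delta$ has nonzero degree in each block. By parabolic descent, $\Or_\gamma(\delta)=0$ unless $E_{k,w_0}[\gamma]$ is a field. As $n$ is prime, either $\gamma$ is central or $P$ is irreducible.

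If $P$ is irreducible, then $v_p(w_P)=k$ because $n\neq p$. Multiplication of $\gamma$ by $\mu_{p^k}$ permutes these polynomials freely, as one sees on determinants, and it preserves their contributions. Each orbit therefore contributes $p^kI_P(f)\Or_P(\delta)\Or_P(\Psi)$, and $p^kI_P(f)\in\Zp$ by \eqref{geom}. If $\Or_P(\delta)\not\equiv0$, then $q$ detects $P$ and $\Or_P(\Psi)\equiv0$. So all these contributions are $\equiv0$.

The central elements which contribute are the roots of unity of $E_k$. Together they give
\[ |\mu(E_k)|\cdot V\cdot f(1)\cdot\prod_{i=1}^{n-1}(1-q^i). \]
The number $f(1)$ is a unit by \eqref{ct}, and $v_p(1-q^i)=k+v_p(i)$. By lemma \ref{vol} the valuation of this product is $-v_p(n)=0$. Hence $I(f\delta\Psi)\in\Zp^\times$, and lemma \ref{spec} concludes the proof. \qed

\section{Construction of some automorphic forms II}\label{II}

We now prove proposition \ref{main} when $m>1$. Then $p$ is odd, $p\nmid 2n-3$, and the only roots of unity in $E_k$ are $\pm1$.

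\subsection{Orbital integrals at inert places} In this subsection only, $E/F$ is an unramified quadratic extension of $l$-adic fields with $l\neq p$. Let $T\subset G$ be the diagonal torus, so $T(F)=(E^1)^n$, where $E^1$ is the group of elements of norm one. For $\epsilon\in\{0,1\}^n$, let $V_\epsilon$ be $E^n$ with the form $\sum\varpi^{\epsilon_i}x_i\overline x_i$. For regular $\gamma\in T(F)$ and spherical $f$, the stable orbital integral is
\[ \SO_\gamma(f)=\sum_\epsilon\ \sum_{\Lambda\subset V_\epsilon\text{ self-dual}} f(\inv(\Lambda,\gamma\Lambda)), \]
where $\inv$ denotes the relative position of two lattices. Only the $\epsilon$ of even sum contribute.

Call a regular $\gamma$ \emph{mild} if at most one pair of its entries is congruent modulo $\varpi$. Its \emph{depth} is $e(\gamma)=\max_{i\neq j}v(\gamma_i-\gamma_j)$.

\begin{lemme}\label{inert} Let $\Omega$ be a finite set of mild elements. There are $\Zp$-valued spherical functions $f^0$ and $f^1$ such that, for all $\gamma\in\Omega$,
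\[ \SO_\gamma(f^0)\equiv1,\qquad \SO_\gamma(f^1)\equiv(q+1)\,\frac{q^{e(\gamma)}-1}{q-1}. \]
The same combinations of double cosets have the same orbital integrals modulo $p$ over every unramified extension of $F$ of $p$-power degree.
\end{lemme}

\begin{proof} The last assertion follows by letting the Galois group of the extension act on the lattices which are counted: the fixed lattices are those defined over $E$. Put $B=1+(q+1)(q^{e}-1)/(q-1)$, with $e=e(\gamma)$. We shall prove that $\SO_\gamma(1)=B$, and find one function $f$ such that
\begin{equation}\label{goal}
\SO_\gamma(f)\equiv 4n-6+(n-2)(n-3)B\qquad\text{for all }\gamma\in\Omega .
\end{equation}
Then $f^0=(f-(n-2)(n-3))/(4n-6)$ and $f^1=1-f^0$ answer the question. \ps

{\it Step 1: base change.} Let $\breve F$ be the completed maximal unramified extension of $F$, and $\phi$ its Frobenius. On lattices in $\breve F^n$ put $\sigma_\epsilon\Lambda=\varpi^{-\epsilon}\phi(\Lambda)^\vee$, the dual being taken for the standard bilinear form. Then $\sigma=\sigma_0$ is the Frobenius of $G$, we have $\sigma_\epsilon^2=\phi^2$, and the fixed points of $\sigma_\epsilon$ are the self-dual lattices of $V_\epsilon$. Let $\theta=(1,0,\dots,0,-1)$. For even $r>0$ put
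\[ X_\epsilon=\{\Lambda:\inv(\Lambda,\sigma_\epsilon\Lambda)=\theta\},\qquad N_r=\sum_\epsilon|\{\Lambda\in X_\epsilon:\phi^r\Lambda=\gamma\Lambda\}|. \]

Let $F'/F$ be the unramified extension of degree $r$. By Lang's theorem there is $c\in T(\OO_{\breve F})$ with $c^{-1}\phi^r(c)=\gamma$. The elements $\varpi^{-\epsilon}c^{-1}\sigma(c)$ lie in $T(F')$. They represent the $2^n$ $\sigma$-conjugacy classes of $G(F')=\GL_n(F')$ with norm $\gamma$. The substitution $\Lambda=c\Lambda'$ shows that $N_r$ is the stable twisted orbital integral, at these classes, of the characteristic function of the double coset $\theta$.

The fundamental lemma for base change (\cite{Cl}, \cite{La1}) now gives $N_r=\SO_\gamma(f_r)$, where $f_r$ is the image of that characteristic function under the base change homomorphism. The function $f_r$ does not depend on $\gamma$. It is $\Z[1/q]$-valued, because the Satake isomorphisms of $G(F)$ and $G(F')$ are defined over this ring. \ps

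{\it Step 2: localization.} The lattices counted by $N_r$ lie in a bounded set which is independent of $r$. Indeed, by \cite{RZ}, every $\Lambda\in X_\epsilon$ is at bounded distance from a point $y$ of the building fixed by $\sigma_\epsilon$. If $\phi^r\Lambda=\gamma\Lambda$, the distance from $y$ to $\gamma y$ is bounded. This confines $y$ to a bounded set, as $\gamma$ is semisimple with compact centralizer.

Let $Y\subset X_\epsilon$ consist of the lattices lying between $\varpi^{a}\OO_{\breve F}^n$ and $\varpi^{-a}\OO_{\breve F}^n$, with $a$ so large that $Y$ contains this bounded set. By \cite{Zh} and \cite{BS}, $Y$ is the set of points of the perfection of a quasi-projective variety over $\mathbb F_{q^2}$. The group $T(F)$ acts on it through a finite quotient. By the Lefschetz formula, the contribution of $\epsilon$ to $N_r$ is the alternating trace of $\gamma^{-1}\phi^r$ on $H^*_c(Y,\Q_p)$. The eigenvalues of $\phi^2$ are $p$-adic units. So for sufficiently divisible $r$, this trace is congruent to that of $\gamma^{-1}$.

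Write $\gamma=su$, where the entries of $s$ are the Teichm\"uller representatives of those of $\gamma$. By the fixed point formula of Deligne and Lusztig \cite[Thm.~3.2]{DL}, $\gamma^{-1}$ has the same alternating trace on $H_c^*(Y)$ and on $H^*_c(Y^s)$. Applying the Lefschetz formula to $Y^s$, we conclude that for sufficiently divisible $r$, we may compute $N_r$ modulo $p$ by counting only the lattices stable under $s$. \ps

{\it Step 3: counting.} Number the entries so that the congruent pair, if there is one, is $(1,2)$. An $s$-stable lattice has the form $\Lambda_{12}\oplus\Lambda_3\oplus\dots\oplus\Lambda_n$. In rank one, each integer is the relative position attached to exactly one pair $(\epsilon_i,\Lambda_i)$. If $e=0$, then $\Lambda_{12}$ splits as well. We get $\SO_\gamma(1)=1$ and $N_r\equiv n(n-1)$, in agreement with \eqref{goal}.

Assume $e>0$. Let $N(\mu)$ be the number of triples $(\epsilon_1,\epsilon_2,\Lambda_{12})$ with relative position $\mu$ and $\phi^r\Lambda_{12}=\gamma\Lambda_{12}$. The lattices with $\mu=(0,0)$, $(1,0)$, $(0,-1)$ or $(1,-1)$ are the only ones needed, and
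\[ N_r\equiv N(1,-1)+(n-2)\big(N(1,0)+N(0,-1)\big)+(n-2)(n-3)N(0,0). \]
Also $\SO_\gamma(1)=N(0,0)$, since a $\gamma$-stable lattice is $s$-stable.

Up to isomorphism the data depend only on $\epsilon$ modulo $2$. Adding $(1,1)$ to $(\epsilon_1,\epsilon_2)$ shifts $\mu$ by $\pm(1,1)$, and scaling $\Lambda_{12}$ by $\varpi$ shifts it by $\pm(2,2)$. Hence $N(\mu)$ is the number of vertices $x$ of the tree of $\mathrm{PGL}_2(\breve F)$ which satisfy $\phi^rx=\gamma x$ and are at distance $\mu_1-\mu_2$ from their Frobenius image. The Frobenius is that of the split form of $\mathrm{PGL}_2$ if $\mu_1+\mu_2$ is even, and that of the anisotropic form otherwise.

In the anisotropic case, the Frobenius reverses an edge and fixes only its midpoint. So $N(1,0)=N(0,-1)=2$.

In the split case, $\gamma$ is an element of depth $e$ of the unramified elliptic torus. The rational vertices it fixes form a ball of radius $e$ in the $(q+1)$-regular tree, with $B$ vertices and $B-1$ edges. So $N(0,0)=B$. The vertices counted by $N(1,-1)$ are non-rational neighbours of this ball. Each vertex of the ball has $q^r+1$ neighbours with $\phi^rx=\gamma x$, and the rational ones among them lie in the ball. Hence
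\[ N(1,-1)=(q^r+1)B-2(B-1), \]
which is $\equiv 2$ when $q^r\equiv1$. This proves \eqref{goal} with $f=f_r$, for $r$ sufficiently divisible.
\end{proof}

\subsection{Choice of a test function}\label{choice} We return to the global situation. Enlarging $k_0$, and replacing $\Sigma$ by the places above it, we may assume that all the residue fields of $F_{k_0}$ of characteristic $\neq p$ have more than $n$ elements. Write $E=E_{k_0}$ and $F=F_{k_0}$, and let $E^1$ be the group of elements of norm one. All the choices below are independent of $k$. \ps

{\it The places $\RR$.} Let $M_0$ be the compositum of $E(\mu_p)$ and of the finitely many cyclic extensions of $E$ of degree $p$ unramified outside $p$. Choose a finite set $\RR$ of degree one places of $E$ whose Frobenius elements generate $\Gal(M_0/E)$. We take their residue characteristics distinct, and different from $p$ and from those of $\Sigma$. At least one place of $\RR$ has norm $\not\equiv1$.

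Let $h$ be the class number of $E$. Put $\nu=2nh\cdot2\rho$ and $\lambda=\nu-2\rho$. Choose $\alpha=(\alpha_i)\in(E^1)^n$ with valuations $\nu$ at each place of $\RR$, and with entries which are units outside $\RR\cup\overline{\RR}$.

Let $\BB$ be the set of $\beta\in(E^1)^n$ such that:
\begin{itemize}
\item the $\beta_a$ are units outside $\Sigma$, $\RR$ and their conjugates;
\item at each place of $\Sigma$, their valuations form an exponent of $\Phi$;
\item at each place of $\RR$, their valuations are distinct, have sum $0$, and are at most $\nu_1$ in absolute value.
\end{itemize}
The set $\BB$ is finite and contains $\alpha$. Each $\beta\in\BB$ has distinct entries and satisfies $\prod\beta_a=\pm1$. Let $\mathcal D$ be the finite set of all ratios $\beta_a/\beta_b$ with $\beta\in\BB$, including $1$. \ps

{\it The linking places.} Choose $n-1$ places $\gs_1,\dots,\gs_{n-1}$ of $F$ whose Frobenius elements generate the cyclic group $\Gal(F(\mu_p)/F)$ of order $2m$. They are inert in $E$, and their norms are $\not\equiv-1$. We take the norms so large that the elements of $\mathcal D$ are distinct modulo each $\gs_i$, and that for each $i$ there is a tuple $y=(y_1,\dots,y_n)$ of norm one elements of $E_{\gs_i}$ satisfying:
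\begin{itemize}
\item[(L1)] $\alpha_iy_i-\alpha_{i+1}y_{i+1}$ has valuation $1$;
\item[(L2)] if $c\in\{0,\pm1\}^n$ is not a multiple of $\mathbf e_i-\mathbf e_{i+1}$, then $\prod_j y_j^{c_j}$ is not congruent modulo $\gs_i$ to an element of $\mathcal D$.
\end{itemize}
Such a tuple exists. Indeed, eliminate $y_{i+1}$ modulo $\gs_i$ by (L1). Each monomial in (L2) becomes a nonconstant monomial with exponents of size at most $2$. So each forbidden congruence holds for a proportion at most $2/(q+1)$ of the choices. \ps

{\it The element $\gamma$.} We choose successively elements $z_1,\dots,z_n\in\OO_E$ generating degree one primes of new residue characteristics. We set $y_j=z_j/\overline z_j$ and $\gamma_j=\alpha_jy_j$. By Dirichlet's theorem and Hilbert's theorem 90, we may prescribe $y_j$ modulo the squares of finitely many inert places. At the $\gs_i$ we prescribe the tuples above. At each other inert place where two of $\gamma_1,\dots,\gamma_{j-1}$ are congruent, we ask that $\gamma_j$ be congruent to none of them. Then $\gamma=(\gamma_j)$ is mild at every inert place, and has depth $1$ at each $\gs_i$.

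Call \emph{competitors} the finitely many tuples $\gamma'$ of the form
\begin{equation}\label{comp}
\gamma'_a=\beta_a\prod_{j\in J_a}y_j,
\end{equation}
where $\beta\in\BB$ and $J_1,\dots,J_n$ is a partition of $\{1,\dots,n\}$ into possibly empty parts. \ps

{\it The function $f$.} For $k\geq k_0$, define $f=\bigotimes f_v\in\HH_k$ by taking:
\begin{itemize}
\item $\Phi^\vee$ above $\Sigma$, and $(\Delta m_\lambda)^\vee$ above $\RR$;
\item the characteristic function of the double coset $(1,0,\dots,0)$ above each $(z_j)$;
\item above $\gs_i$, the function $f^1$ of lemma \ref{inert}, for the set $\Omega$ formed by $\gamma$ and the competitors whose entries are distinct modulo $\gs_i$;
\item above each other inert place where $\gamma$ has positive depth, the function $f^0$ for $\Omega=\{\gamma\}$;
\item the unit element elsewhere.
\end{itemize}
This function is invariant under $\Gal(E_k/E)$. Some integer $N$, prime to $p$ and independent of $k$, clears the denominators of the characteristic polynomials on its support. We take $N$ divisible by all the places listed above, and we take $\QQ'$ and $\Psi$ as in lemma \ref{crible}.

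\subsection{Descent to the bottom of the tower} By lemmas \ref{hyp} and \ref{small}, each $P$ contributing to $I(f\Psi)$ belongs to $\PP_k$, and has roots of distinct integral valuations above $\RR$. So it splits into linear factors at these places. One of them has norm $\not\equiv1$, hence $p\nmid w_P$ and $I_P(f)\in\Zp$. Therefore
\[ I(f\Psi)=\sum_{P\in\PP_k}I_P(f)\Or_P(\Psi)\equiv\sum_{P\text{ undetected}}I_P(f), \]
where ``undetected'' refers to the primes of $\QQ'$. The $p$-group $\Gal(E_k/E)$ permutes the undetected polynomials and preserves $I_P(f)$. So we may keep only the $P$ with coefficients in $E$. These lie in a finite set independent of $k$. By lemma \ref{filter} (ii), those with all their roots in $E$ are undetected.

\begin{lemme}\label{nonsplit} Let $k$ be large. If $P\in\PP_k\cap E[X]$ is undetected and $I_P(f)\not\equiv0$, then all the roots of $P$ lie in $E$.
\end{lemme}

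\begin{proof} Let $M$ be the splitting field of $P$ over $E$. It is a CM field, Galois over $F$. The places of $\RR$ split completely in $M$, as the Newton polygons show. So $M\cap M_0=E$. In particular $M$ is linearly disjoint from $\Q(\mu_{p^\infty})$ over $E$.

Suppose that $\Gal(M/E)$ has an element of prime order $d\neq p$. By lemmas \ref{primes} and \ref{crible}, it is the Frobenius at some place above $\QQ'$. Then $P$ is detected, by lemma \ref{filter} (i). Hence $\Gal(M/E)$ is a $p$-group.

Suppose now that $P$ has a root $t\notin E$. Then $E(t)$ contains a cyclic extension of $E$ of degree $p$. This extension is not in $M_0$, so it ramifies at a prime $\mathfrak l\nmid p$. It comes from a cyclic extension of $F$ of degree $p$. So the prime of $F$ below $\mathfrak l$ has norm $\equiv1$, and splits in $E\subset F(\mu_p)$. In $E_k(t)$ the ideal generated by $\mathfrak l$ is a $p$-th power $\mathfrak m^p$.

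Assume $p\nmid h_P$. Then $(\mathfrak m/\overline{\mathfrak m})^{h_P}$ is generated by an element $b$ of modulus one. The conjugates of $b$ over $E_k$ generate the same ideal of $ME_k$. So they differ from $b$ by units of modulus one, that is, by roots of unity. These have order prime to $p$, as $\mu_p\not\subset ME_k$. Hence $b^a\in E_k$ for some $a$ prime to $p$. But the valuation of $b^a$ at a prime of $E_k$ above $\mathfrak l$ is $ah_P/p$, which is not an integer. So $p\mid h_P$, and $I_P(f)\equiv0$ by \eqref{geom}, contrary to the assumption.
\end{proof}

\subsection{The split polynomials} Let $P=\prod(X-\gamma'_a)$, with distinct $\gamma'_a\in E^1$. The conjugacy classes with polynomial $P$ correspond to the tuples of totally positive classes $a_1,\dots,a_n\in F_k^\times/\mathrm NE_k^\times$ with trivial product. Since $\gp$ does not split, class field theory shows that such a tuple is uniquely given by its parities $\epsilon\in\{0,1\}^n$ at the inert places. These may be chosen freely, provided that they have even sum and are almost all zero. So \eqref{geom} becomes
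\begin{equation}\label{prod}
I_P(f)=\frac{h_P}{2^n}\prod_{v\text{ inert}}\SO_{\gamma'}(f_v)\prod_{v\text{ split}}\Or_{\gamma'}(f_v).
\end{equation}
Up to a power of $2$, $h_P$ is the $n$-th power of the relative class number of $E_k$. Exactly one prime ramifies in $E_k/E_1$, and it is totally ramified. So (H) and Nakayama's lemma give $p\nmid h_P$ (see \cite[Prop.~13.22]{Wa}).

For $\gamma'=\gamma$, every factor of \eqref{prod} is a unit. This follows from lemma \ref{inert} at the inert places. At the split places it follows from the descent formula, from lemma \ref{hyp}, and from the assumption on the constant term of $\Phi$.

Conversely, assume $I_P(f)\not\equiv0$. The factors at the split places show that $\gamma'$ is a competitor, which we write as in \eqref{comp}. By the choice of $f^1$, for each $i$ there are $a\neq b$ with $\gamma'_a$ congruent to $\gamma'_b$ modulo $\gs_i$. The sets $J_a$ and $J_b$ are not both empty, since $\beta_a/\beta_b$ is not $1$ modulo $\gs_i$. By (L2) we have, up to order, $J_a=\{i\}$ and $J_b=\{i+1\}$. By (L1), $\beta_a/\beta_b$ and $\alpha_i/\alpha_{i+1}$ are congruent modulo $\gs_i$, hence equal. As this holds for every $i$, the tuple $\gamma'$ is a permutation of $c\gamma$ for some $c\in E^1$. Taking products gives $c^n=\pm1$, so $c=\pm1$.

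The elements $\gamma$ and $-\gamma$ have distinct polynomials and equal contributions. Therefore $I(f\Psi)$ is congruent to twice a unit, and lemma \ref{spec} ends the proof of proposition \ref{main}. \qed

\section{Proof of theorems 1 and 2}

\subsection{Finite linear groups}\label{finite}

\begin{lemme}\label{group} There is a $\Phi$ as in proposition \ref{main} with the following property. Let $\Gamma\subset\GL_n(\Fb)$ be a finite group, and let $g\in\Gamma$ satisfy $\Phi(g)\neq0$. Then:

{\rm (i)} no ratio of two eigenvalues of $g$ is a root of unity $\neq1$ of order dividing $n(n-1)$;

{\rm (ii)} if $g$ is killed by every character $\Gamma\to\Fb^\times$, then $\Gamma$ is irreducible, and either $\Gamma$ is monomial or it contains a copy of $\SL_n(p^a)$ or $\SU_n(p^a)$ for some $a\geq1$.
\end{lemme}

\begin{proof} Call $\lambda\in\Z^n$ \emph{full} if it has sum $0$ and no zero entry. We first show that there is a finite set of full vectors such that, whenever (ii) fails, the eigenvalues of $g$ satisfy $x^\lambda=1$, in some order, for one of these vectors $\lambda$.

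If $\Gamma$ has a stable subspace of dimension $0<i<n$, then $g$ has determinant $1$ on it and on the whole space. We take $\lambda$ with $i$ entries $n-i$ and $n-i$ entries $-i$.

Assume that $\Gamma$ is irreducible and not monomial. As $n$ is prime, Clifford's theorem shows that each normal subgroup of $\Gamma$ is scalar or irreducible. By Larsen and Pink \cite[Thm.~0.2]{LP}, there are normal subgroups $\Gamma_3\subset\Gamma_2\subset\Gamma_1$ of $\Gamma$ such that $[\Gamma:\Gamma_1]$ is at most a constant $J=J(n)$, $\Gamma_1/\Gamma_2$ is a product of simple groups of Lie type in characteristic $p$, $\Gamma_2/\Gamma_3$ is abelian, and $\Gamma_3$ is a $p$-group. Here $\Gamma_3=1$ and $\Gamma_2$ is scalar. Since a space of prime dimension is not a nontrivial tensor product, either $\Gamma_1=\Gamma_2$ or $\Gamma_1=\Gamma_2Q$ with $Q$ quasisimple and irreducible.

If $\Gamma_1/\Gamma_2$ has bounded order, a fixed power of $g$ is scalar, and a fixed multiple of $(n-1,-1,\dots,-1)$ will do. We may thus ignore finitely many simple groups. Then $Q$ is a quotient of the group of fixed points of a Steinberg endomorphism of a simply connected simple group. By Steinberg's restriction and tensor product theorems \cite[\S13]{St}, the representation of $Q$ comes from a Frobenius twist of a restricted irreducible representation of this algebraic group. Its image $H\subset\SL_n$ lies in one of finitely many conjugacy classes. If $H=\SL_n$, then $Q$ is some $\SL_n(p^a)$ or $\SU_n(p^a)$.

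Suppose that $H\neq\SL_n$, and put $H'=\mathbb G_mH$. We claim that $H'$ contains no conjugate of the cocharacter $\mathrm{diag}(x,1,\dots,1)$. Otherwise, let $D\oplus W$ be the corresponding decomposition, with $\dim D=1$. The group $H'$ is generated by the centralizer of the cocharacter and by two unipotent groups $U^+\subset\mathrm{Hom}(W,D)$ and $U^-\subset\mathrm{Hom}(D,W)$. These are linear subspaces, being stable under scaling. The common kernel of $U^+$ in $W$ is stable under $H'$, hence zero. So $U^+=\mathrm{Hom}(W,D)$, and dually $U^-=\mathrm{Hom}(D,W)$. These two groups generate $\SL_n$, a contradiction.

Consequently, the lattice of characters trivial on a diagonalized maximal torus of $H'$ lies in no coordinate hyperplane. So it contains a full vector $\lambda$. As $g^{J!}\in H'$, the vector $J!\,\lambda$ will do. \ps

Let $b$ be the part of $n(n-1)$ prime to $p$. Put
\[ \Phi_0=\prod_\lambda(1-x^\lambda)\cdot\prod_{i\neq j}\ \sum_{a=0}^{b-1}(x_i/x_j)^a, \]
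where $\lambda$ runs over the vectors found above and their permutations. Every multiple of $\Phi_0$ satisfies (i) and (ii). Moreover $\Phi_0(x,1,\dots,1)$ is nonzero modulo $p$.

Write $\Phi_0=\sum a_\mu m_\mu$, and let $o(\mu)$ be the number of monomials in $m_\mu$. The coefficients of $m_\mu(x,1,\dots,1)$ are integral multiples of $o(\mu)/n$, and $p\neq n$. So some $\mu$ has $a_\mu o(\mu)\not\equiv0$. This number is the constant term of $\Phi=\Phi_0m_{-\mu}$.
\end{proof}

\subsection{End of the proofs} We fix $\Phi$ as in lemma \ref{group}. Let $L\subset\Q_S$ be a finite Galois extension of $\Q$ containing $\mu_{p^2}$. Let $L'$ be the maximal abelian extension of $L$ in $\Q_S$ of degree prime to $p$, which is finite.

By Chebotarev's theorem there is a prime $\ell\neq p$ which splits completely in $L'$ and whose Frobenius generates $\Gal(L(\mu_{p^\infty})/L)\simeq\Z_p$. Each place $w\mid\ell$ of $E_k$ is split, and splits completely in $LE_k$. The places of $L$ above $\ell$ are inert in $LE_k$. So in $\G_{LE_k,S}^{\rm ab}$, the element $\Frob_w$ is the transfer of a Frobenius element of $\G_{L,S}^{\rm ab}$ whose part prime to $p$ is trivial. Thus
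\begin{equation}\label{killed}
\Frob_w\text{ is killed by every continuous character }\G_{LE_k,S}\to\Fb^\times .
\end{equation}

\begin{proof}[Proof of theorem \ref{T2}] Let $n$ be any odd prime. Apply proposition \ref{main} with $\Sigma$ consisting of one place above $\ell$. By \eqref{killed} and lemma \ref{group}, the group $R(\G_{LE_k,S})$ permutes $n$ lines transitively, or contains $\SL_n(2^a)$ or $\SU_n(2^a)$. In each case $n$ divides its order. So $n$ divides $[\Q_S:L]$ for arbitrarily large $L$, and every power of $n$ divides the pro-order of $\G_S$. The powers of $2$ come from cyclotomic fields.
\end{proof}

\begin{proof}[Proof of theorem \ref{T1}] There are arbitrarily large primes $n>23$ with $n\equiv2 \bmod p$ which are not of the form $(t^d-1)/(t-1)$ for a prime power $t$. Indeed, the primes of that form have density zero. For such an $n$ we have $p\nmid n(n-1)(2n-3)$. It suffices to show that the alternating group $\mathfrak A_n$ is a subquotient of $\G_{E_k,S}$ for some $k$.

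Let $C_k$ be the product of the Sylow subgroups of $\G_{E_k,S}^{\rm ab}$ at the primes dividing $n(n-1)$. It is a subgroup of the ray class group of $E_k$ modulo the prime above $p$. Its order is bounded in $k$, by Washington's theorem that the $l$-part of the class number is bounded in the cyclotomic $\Z_p$-extension of an abelian field when $l\neq p$ \cite[\S16.3]{Wa}. Extension of ideals gives maps $C_k\to C_{k+1}$, which are injective because the degree is $p$. So they are bijective from some $k_0$ on.

Let $\Sigma$ consist of one place of $E_{k_0}$ above $\ell$, and of degree one places generating $C_{k_0}$, all of distinct residue characteristics different from $p$. The places above $\Sigma$ generate $C_k$ for all $k\geq k_0$. Let $R$ be given by proposition \ref{main}, and let $\Gamma$ be its image. By \eqref{killed}, lemma \ref{group} (ii) applies to $\Gamma$. If $\Gamma$ contains $\SL_n(p^a)$ or $\SU_n(p^a)$, it contains $\mathfrak A_n$. Otherwise $\Gamma$ is monomial, and induces a transitive group $\Pi$ of permutations of $n$ lines.

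Suppose that $\Pi$ is solvable. By Galois's theorem its order divides $n(n-1)$, and it has a nontrivial abelian quotient. So some $\Frob_w$ with $w$ above $\Sigma$ acts nontrivially on the lines. It has a cycle of some length $d>1$ dividing $n(n-1)$. The eigenvalues of $R(\Frob_w)$ then contain a coset of $\mu_d$, which contradicts lemma \ref{group} (i).

So $\Pi$ is not solvable. The nonsolvable transitive groups of prime degree are known, as a consequence of the classification of finite simple groups \cite{Fe}. For our choice of $n$ they are only $\mathfrak A_n$ and $\mathfrak S_n$.
\end{proof}

\subsection{What remains}\label{open} Condition (H) was used only in lemma \ref{vol} and in formula \eqref{prod}. When it fails, the terms that we isolate are divisible by $p$, and another main term would be needed.

Our method produces representations by showing that a polynomial in some Frobenius eigenvalues does not vanish. It gives no control on tame inertia at $p$. For this reason it does not decide whether $\Q_S$ is dense in $\overline{\Q}_p$.

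\begin{thebibliography}{DGV}

\bibitem[BS]{BS} B. Bhatt, P. Scholze, {\it Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).

\bibitem[Ca]{Ca} J. W. S. Cassels, {\it On a conjecture of R. M. Robinson about sums of roots of unity}, J. reine angew. Math. 238 (1969).

\bibitem[Ch]{Ch} G. Chenevier, {\it On number fields with given ramification}, Compositio Math. 143 (2007).

\bibitem[CC]{CC} G. Chenevier, L. Clozel, {\it Corps de nombres peu ramifi\'es et formes automorphes autoduales}, J. Amer. Math. Soc. 22 (2009).

\bibitem[Cl]{Cl} L. Clozel, {\it The fundamental lemma for stable base change}, Duke Math. J. 61 (1990).

\bibitem[DL]{DL} P. Deligne, G. Lusztig, {\it Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).

\bibitem[De]{De} L. Demb\'el\'e, {\it A non-solvable Galois extension of $\Q$ ramified at $2$ only}, C. R. Math. Acad. Sci. Paris 347 (2009).

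\bibitem[DGV]{DGV} L. Demb\'el\'e, M. Greenberg, J. Voight, {\it Nonsolvable number fields ramified only at $3$ and $5$}, Compositio Math. 147 (2011).

\bibitem[Di]{Di} L. Dieulefait, {\it A non-solvable extension of $\Q$ unramified outside $7$}, Compositio Math. 148 (2012).

\bibitem[Fe]{Fe} W. Feit, {\it Some consequences of the classification of finite simple groups}, Proc. Sympos. Pure Math. 37 (1980).

\bibitem[Go]{Go} L. J. Goldstein, {\it A generalization of the Siegel--Walfisz theorem}, Trans. Amer. Math. Soc. 149 (1970).

\bibitem[Gr]{Gr} B. H. Gross, {\it On the motive of a reductive group}, Invent. Math. 130 (1997).

\bibitem[GG]{GG} B. H. Gross, W. T. Gan, {\it Haar measure and the Artin conductor}, Trans. Amer. Math. Soc. 351 (1999).

\bibitem[Gu]{Gu} L. Guerberoff, {\it Modularity lifting theorems for Galois representations of unitary type}, Compositio Math. 147 (2011).

\bibitem[Ha]{Ha} P. Hartung, {\it Proof of the existence of infinitely many imaginary quadratic fields whose class number is not divisible by $3$}, J. Number Theory 6 (1974).

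\bibitem[Ka]{Ka} D. Kazhdan, {\it Cuspidal geometry of $p$-adic groups}, J. Analyse Math. 47 (1986).

\bibitem[Ko]{Ko} R. Kottwitz, {\it Tamagawa numbers}, Ann. of Math. 127 (1988).

\bibitem[La1]{La1} J.-P. Labesse, {\it Fonctions \'el\'ementaires et lemme fondamental pour le changement de base stable}, Duke Math. J. 61 (1990).

\bibitem[La2]{La2} J.-P. Labesse, {\it Changement de base CM et s\'eries discr\`etes}, in: On the stabilization of the trace formula, International Press (2011).

\bibitem[LP]{LP} M. Larsen, R. Pink, {\it Finite subgroups of algebraic groups}, J. Amer. Math. Soc. 24 (2011).

\bibitem[Lau]{Lau} G. Laumon, {\it Cohomology of Drinfeld modular varieties, Part I}, Cambridge Univ. Press (1996).

\bibitem[Ma]{Ma} I. G. Macdonald, {\it Symmetric functions and Hall polynomials}, 2nd ed., Oxford Univ. Press (1995).

\bibitem[Mi]{Mi} J. S. Milne, {\it Arithmetic duality theorems}, Academic Press (1986).

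\bibitem[RZ]{RZ} M. Rapoport, T. Zink, {\it A finiteness theorem in the Bruhat--Tits building: an application of Landvogt's embedding theorem}, Indag. Math. 10 (1999).

\bibitem[Sm]{Sm} R. Smolensky, {\it Algebraic methods in the theory of lower bounds for Boolean circuit complexity}, Proc. 19th ACM STOC (1987).

\bibitem[St]{St} R. Steinberg, {\it Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. 80 (1968).

\bibitem[TV]{TV} D. Treumann, A. Venkatesh, {\it Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. 183 (2016).

\bibitem[Wa]{Wa} L. C. Washington, {\it Introduction to cyclotomic fields}, 2nd ed., Springer (1997).

\bibitem[Zh]{Zh} X. Zhu, {\it Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. 185 (2017).

\end{thebibliography}

\end{document}
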